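\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\newcommand{\leb}{\operatorname{Leb}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\ck}{\mathcal K}
\newcommand{\ct}{\mathcal T}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[GMY structures with optimal tail]{Gibbs-Markov-Young structures with optimal tail for hyperbolic SRB measures}
\author{Claude}
\date{Autonomous unpublished manuscript}
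\subjclass[2020]{37A25, 37C40, 37D25, 37D30}
\keywords{SRB measure, Gibbs-Markov-Young structure, recurrence times, decay of correlations, large deviations}

\begin{abstract}
We extend the theorem of Alves and Li on Gibbs-Markov-Young structures from partially hyperbolic attractors to all ergodic hyperbolic SRB measures of $C^{1+}$ diffeomorphisms. The dimension and the rate of decay are arbitrary, and no dominated splitting is required. The recurrence time is a first return time, and its tail is bounded by the tail of hyperbolic times plus an exponentially small term. As an application we prove an exact converse to Young's polynomial estimates. A structure with tail $O(n^{-a-1})$ exists if and only if large deviations are $O(n^{-a})$ and, in the mixing case, if and only if correlations are $O(n^{-a})$. Here the observables may depend on the Oseledets splitting; when that splitting is dominated, functions on the manifold suffice.
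\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Markov partitions reduce the ergodic theory of a uniformly hyperbolic attractor to that of a subshift. Young \cite{Y1,Y2} found a substitute suited to nonuniform hyperbolicity: a single rectangle, cut into countably many strips, each of which comes back across the rectangle at its own time. Such a \emph{Gibbs-Markov-Young (GMY) structure} carries an SRB measure when the recurrence time is integrable, and the tail of that time bounds correlations and large deviations. The difficulty is to build the structure and to estimate its tail from information on the derivative.

For non-uniformly expanding maps this was done by Alves, Luzzatto and Pinheiro \cite{ALP} for polynomial rates, and by Gou\"ezel \cite{G2} for (stretched) exponential rates. For diffeomorphisms with a dominated splitting $E^s\oplus E^{cu}$, the corresponding results are due to Alves and Pinheiro \cite{AP} and to Alves and Li \cite{AL}; see also \cite{ADLP}. Splittings $E^{cs}\oplus E^u$ are treated in \cite{Ca,AM2}. In all these works on diffeomorphisms one of the two bundles is uniformly hyperbolic.

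Without that assumption, Climenhaga, Luzzatto and Pesin \cite{CLP} built first return towers for surface diffeomorphisms and gave conditions that control their tails. They use domains bounded by stable and unstable curves, which confines the construction to dimension two. Symbolic models exist in every dimension \cite{S,BO}. Buzzi, Crovisier and Sarig \cite{BCS} used them to obtain exponential tails for measures of maximal entropy under a strong recurrence property of Pesin blocks.

One may also ask whether the statistics of a system determine the tail of its best structure. Young's theorem passes from tail $n^{-a-1}$ to correlations $n^{-a}$. For expanding maps, correlations $n^{-a}$ against all bounded observables give back the tail $n^{-a+1}$ by \cite{AFLV}, and $n^{-a}$ by \cite{BS}. Alves, Matias and Melbourne \cite{AM1,AMM} recently obtained the tail $n^{-a}$ for splittings $E^s\oplus E^{cu}$, assuming decay against all bounded observables that are constant on stable leaves. As they point out, one power of $n$ is still lost, and decay for H\"older observables alone did not seem to be enough.

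The goal of this work is to remove these restrictions for diffeomorphisms. We build a GMY structure with tail estimates for every ergodic hyperbolic SRB measure, and we show that its tail has the best possible polynomial or stretched exponential order.

The rectangle is obtained by saturating a set under almost returns, an idea of \cite{CLP}. In place of their planar domains we use a small box at a non-periodic point, so that all returns are long, in the spirit of the nice and nested sets of \cite{RL,P}. The form of the main tail estimate comes from \cite{G2,AL}, but we prove it by a packing argument of John--Nirenberg type.

\subsection{Gibbs-Markov-Young structures}

Throughout, $f$ is a $C^{1+\alpha}$ diffeomorphism of a compact Riemannian manifold $M$, with $0<\alpha\le1$. The volume on a submanifold $\gamma$ is denoted by $\leb_\gamma$.

A \emph{continuous family} is a family of pairwise disjoint embedded disks which is compact in the $C^1$ topology. A set $\Lambda$ has a \emph{product structure} if $\Lambda=(\bigcup\Gamma^u)\cap(\bigcup\Gamma^s)$ for two continuous families of complementary dimensions, where each $\gamma^u\in\Gamma^u$ meets each $\gamma^s\in\Gamma^s$ transversally in exactly one point. An \emph{$s$-subset} is obtained by reducing $\Gamma^s$, and a \emph{$u$-subset} by reducing $\Gamma^u$. We write $\gamma^u(x),\gamma^s(x)$ for the disks through $x\in\Lambda$, and $J^u$ for the Jacobian along the disks of $\Gamma^u$ and their iterates.

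\begin{Definition}
A set $\Lambda$ with a product structure is a \emph{GMY structure} if there are $C,\zeta>0$ and $0<\beta<1$ for which the following hold.
\begin{itemize}
\item[(P$_0$)] $\leb_\gamma(\Lambda)>0$ for every $\gamma\in\Gamma^u$.
\item[(P$_1$)] There are disjoint $s$-subsets $\Lambda_1,\Lambda_2,\dots$, covering $\leb_\gamma$-almost all of $\Lambda\cap\gamma$ for every $\gamma\in\Gamma^u$, and integers $R_i\ge1$, such that $f^{R_i}\Lambda_i$ is a $u$-subset and, for $x\in\Lambda_i$,
$$f^{R_i}\gamma^s(x)\subset\gamma^s(f^{R_i}x),\qquad f^{R_i}\gamma^u(x)\supset\gamma^u(f^{R_i}x).$$
\item[(P$_2$)] $d(f^nx,f^ny)\le C\beta^nd(x,y)$ for $y\in\gamma^s(x)$ and $n\ge0$.
\item[(P$_3$)] $d(f^{-n}x,f^{-n}y)\le C\beta^nd(x,y)$ for $y\in\gamma^u(x)$ and $n\ge0$. If also $x,y\in\Lambda_i$, then
$$\log\frac{J^uf^{R_i}(x)}{J^uf^{R_i}(y)}\le Cd(f^{R_i}x,f^{R_i}y)^\zeta.$$
\item[(P$_4$)] (a) $\log\prod_{i\ge n}J^uf(f^ix)/J^uf(f^iy)\le C\beta^n$ for $y\in\gamma^s(x)\cap\Lambda$ and $n\ge0$.

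\noindent(b) The stable holonomy $\phi\colon\gamma\cap\Lambda\to\gamma'\cap\Lambda$ between any $\gamma,\gamma'\in\Gamma^u$ is absolutely continuous, with Jacobian $\prod_{i\ge0}J^uf(f^ix)/J^uf(f^i\phi x)$.
\end{itemize}
The \emph{recurrence time} is defined by $R|\Lambda_i=R_i$, and $F=f^R$ is the \emph{induced map}.
\end{Definition}

These are the conditions of \cite{AL}, with slightly stronger contraction in (P$_2$) and (P$_3$). The map $F$ has an invariant probability $\nu$ with absolutely continuous conditional measures on $\Gamma^u$ \cite{Y1}. When $R$ is integrable, the normalization of $\sum_{j\ge0}f^j_*(\nu|\{R>j\})$ is \emph{the SRB measure of the structure}.

\subsection{Hyperbolic SRB measures}

A \emph{hyperbolic SRB measure} is an invariant probability with nonzero Lyapunov exponents, some of them positive, whose conditional measures on unstable manifolds are absolutely continuous. Visits to the following sets will play the role of hyperbolic times. Put $L=2+\log\max\|Df^{\pm1}\|$, and fix $1\le u<\dim M$ and $0<\chi\le1$.

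\begin{Definition}
For $\eps>0$ and $\ell\ge1$, the \emph{hyperbolic block} $P(\eps,\ell)$ is the set of points $x$ admitting a splitting $T_xM=E^u\oplus E^s$ with $\dim E^u=u$, and a \emph{weight} $(w_k)_{k\in\ZZ}$ with $w_k\le w_0=0$ and $|w_{k+1}-w_k|\le L$, such that
\begin{equation}\label{block}
\|Df^{j-i}|E^*_i\|\le\ell\,e^{\eps(|i|+|j|)}\,e^{w_j-w_i-\chi|j-i|}
\end{equation}
both for $*=s$, $j\ge i$ and for $*=u$, $j\le i$. Here $E^*_i=Df^iE^*$.
\end{Definition}

The choice $w\equiv0$ gives Pesin blocks. Other weights account for the hyperbolic times of a dominated splitting; see Section~\ref{s.dom}. Given a block $P$, we write
$$N_n(x)=\#\{0\le j<n: f^jx\in P\},\qquad N_R(x)=N_{R(x)}(x).$$

\begin{maintheorem}\label{A}
Let $\mu$ be an ergodic hyperbolic SRB measure with $u$ positive exponents, and let $\chi$ be smaller than the modulus of every exponent. For each sufficiently small $\eps>0$ there is a GMY structure $\Lambda\subset\supp\mu$ whose SRB measure is $\mu$ and whose recurrence time is the first return time to $\Lambda$, with the following property. For every block $P=P(\eps,\ell)$ there are $C,c>0$ such that, for all $n,k\ge1$ and $\gamma\in\Gamma^u$:
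\begin{enumerate}
\item $\mu\{x\in\Lambda: N_R(x)\ge k\}\le Ce^{-ck}$;
\item $\sum_{j\ge n}\leb_\gamma\{R>j\}\le C\mu\{N_n<k\}+Cne^{-ck}$;
\item for $\mu$-almost every $x$ and every disk $D$ around $x$ in its unstable manifold,
$$\leb_\gamma\{R>n\}\le C_D\left(\leb_D\{N_n<k\}+e^{-ck}\right),$$
where $C_D$ does not depend on $n,k,\gamma$.
\end{enumerate}
\end{maintheorem}

In applications $k$ is proportional to $n$. The summation in item (2) gains one power of $n$ for polynomial rates.

\subsection{Dominated splittings}

When there is a dominated splitting, the SRB measure need not be given in advance. Let $K$ be a compact invariant set with a continuous invariant splitting $E^{cs}\oplus E^{cu}$ such that $\|Df|E^{cs}_x\|\,\|Df^{-1}|E^{cu}_{fx}\|<1$ on $K$. A \emph{$cu$-disk} is a $C^{1+}$ disk of dimension $\dim E^{cu}$, tangent to a narrow cone field around $E^{cu}$. Fix $0<\sigma<1$. Following \cite{ABV}, we call $n\ge1$ a \emph{simultaneous hyperbolic time} for $x\in K$ if
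$$\prod_{j=n-k+1}^n\|Df^{-1}|E^{cu}_{f^jx}\|\le\sigma^k\quad(1\le k\le n),\qquad\prod_{j=n}^{n+k-1}\|Df|E^{cs}_{f^jx}\|\le\sigma^k\quad(k\ge1).$$
Let $h_n(x)$ be the number of such times in $[1,n]$.

\begin{maintheorem}\label{B}
Let $D\subset K$ be a $cu$-disk with $\limsup_n\frac1n\int h_n\,d\leb_D>0$. Then there is a GMY structure $\Lambda\subset K$ whose recurrence time is the first return time and is integrable. Moreover, there are $C,c>0$ such that, for all $n,k\ge1$ and $\gamma\in\Gamma^u$,
$$\leb_\gamma\{R>n\}\le C\leb_D\{h_n<k\}+Ce^{-ck}.$$
\end{maintheorem}

Given $b>0$, the \emph{expansion time} $\mathcal E(x)$ is the least $m\ge1$ such that
$$\frac1n\sum_{j=1}^n\log\|Df^{-1}|E^{cu}_{f^jx}\|<-b\quad\text{for all }n\ge m,$$
and $\mathcal E(x)=\infty$ if there is no such $m$.

\begin{maincorollary}\label{C}
Assume that $\|Df|E^{cs}\|<1$ on $K$, and that $\mathcal E$ is finite on a subset of positive measure of a $cu$-disk $D\subset K$. Then there are a GMY structure $\Lambda\subset K$ and $C,c'>0$ such that
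$$\leb_\gamma\{R>n\}\le C\leb_D\{\mathcal E>n\}+Ce^{-c'n}\quad\text{for all }n\ge1,\ \gamma\in\Gamma^u.$$
\end{maincorollary}

Theorem A of \cite{AL} assumes in addition that $K$ is transitive and that $\leb_D\{\mathcal E>n\}=O(e^{-cn^\tau})$. It gives the tail $O(e^{-dn^\tau})$ for some $d>0$. Corollary~\ref{C} contains that result, and gives $d=c$ when $\tau<1$.

\subsection{Statistical properties}

Let $\mu$ be an ergodic hyperbolic SRB measure, with Oseledets splitting $E^u\oplus E^s$. Let $\widehat M$ be the compact manifold of triples $(x,E,E')$, where $E,E'\subset T_xM$ are subspaces of dimensions $u$ and $\dim M-u$. A \emph{projective observable} is a function $\varphi(x)=\hat\varphi(x,E^u_x,E^s_x)$ with $\hat\varphi\colon\widehat M\to\mathbb R$. We call it continuous, H\"older or smooth when $\hat\varphi$ is. Write $S_n\varphi=\sum_{j=0}^{n-1}\varphi\circ f^j$.

\begin{maintheorem}[Large deviations]\label{D}
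For each $a>0$ the following are equivalent.
\begin{enumerate}
\item $\mu$ is the SRB measure of some GMY structure with $\leb_\gamma\{R>n\}=O(n^{-a-1})$.
\item The structure constructed for Theorem~\ref{A} satisfies $\leb_\gamma\{R>n\}=O(n^{-a-1})$.
\item For every continuous projective observable $\varphi$ and every $t>0$,
$$\mu\Big\{\Big|\frac1nS_n\varphi-\int\varphi\,d\mu\Big|>t\Big\}=O(n^{-a}).$$
\end{enumerate}
For each $0<\tau\le1$, the equivalence also holds with all three rates replaced by ``$O(e^{-cn^\tau})$ for some $c>0$''.
\end{maintheorem}

\begin{maintheorem}[Decay of correlations]\label{E}
If $\mu$ is mixing, then the polynomial conditions of Theorem~\ref{D} are also equivalent to:
\begin{enumerate}
\item[(4)] for all H\"older projective observables $\varphi,\psi$,
$$\int\varphi\,(\psi\circ f^n)\,d\mu-\int\varphi\,d\mu\int\psi\,d\mu=O(n^{-a}).$$
\end{enumerate}
\end{maintheorem}

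If $E^u\oplus E^s$ extends continuously to $\supp\mu$, in particular if it is dominated, the proofs show that it is enough to have (3) or (4) for $C^\infty$ functions on $M$. In the setting of \cite{AM1,AMM}, this recovers the missing power of $n$ and removes the need for decay against bounded observables.

One natural implication is not proved here. We do not know whether (stretched) exponential decay of correlations forces a tail with the same exponent $\tau$.

\section{Preliminary results}

The number $\eps$ is always small in terms of $f$ and $\chi$. In this section and the next, the constants implicit in $O(\cdot)$ depend only on $f$ and $\chi$, while $C$ may also depend on the block. We omit integer parts and set
$$\lambda=e^{-\chi/4},\qquad\beta=\lambda^{\alpha/2}.$$
The definition of a block is symmetric under time reversal, and we use the reversed statements freely.

Nearby orbits are read, at each time, in a common chart. The \emph{chords} $v_k=f^kz-f^kz'$ then solve $v_{k+1}=B_kv_k$, where $B_k$ is the mean of $Df$ on the segment joining $f^kz$ to $f^kz'$. We call $(B_k)$ the \emph{cocycle of the pair} $z,z'$; for $z=z'$ it is the derivative. A change of charts produces a relative error of the order of the distances involved, which is negligible below.

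\subsection{Adapted norms and cones}

Let $x\in P=P(\eps,\ell)$, with a given splitting and weight. For $v\in E^s_i$ or $v\in E^u_i$ put
$$\|v\|_i^2=\sum_j e^{2(w_i-w_j)+2(\chi-2\eps)|j-i|}\,|Df^{j-i}v|^2,$$
summing over $j\ge i$ or $j\le i$ respectively. In general, put $\|v^u+v^s\|_i=\max\{\|v^u\|_i,\|v^s\|_i\}$. In these norms $Df^{\pm1}$ has norm $O(1)$. Moreover, $Df$ multiplies lengths in $E^s_i$ by at most $e^{w_{i+1}-w_i-\chi+2\eps}$, and lengths in $E^u_i$ by at least $e^{w_{i+1}-w_i+\chi-2\eps}$.

If $v^u\in E^u_i$ and $v^s\in E^s_i$ are unit vectors, then \eqref{block} gives $|Df^mv^u|\ge2|Df^mv^s|$ for some $m\le C+O(\eps)|i|$. Hence $|v^u-v^s|\ge e^{-2Lm}$, and therefore
\begin{equation}\label{norms}
\tfrac12|v|\le\|v\|_i\le Ce^{O(\eps)|i|}|v|.
\end{equation}
This bound on the angle also shows that the triples (point, splitting, weight) satisfying \eqref{block} form a compact set. In particular $P$ is compact.

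Define the cones $\ck^u_i=\{\|v^s\|_i\le\|v^u\|_i\}$ and $\ck^s_i=\{\|v^u\|_i\le\|v^s\|_i\}$. A cocycle $(B_k)$ \emph{follows} $x$ on $[i,j]$ if $B_k-Df(f^kx)$ has adapted norm at most $\eps$ for $i\le k<j$.

\begin{Lemma}\label{cones}
Let $(B_k)$ and $(B'_k)$ follow $x$ on $[i,j]$, and let $v_{k+1}=B_kv_k$.
\begin{enumerate}
\item If $v_i\in\ck^u_i$, then $v_j\in\ck^u_j$ and $\|v_j\|_j\ge e^{w_j-w_i+(\chi-O(\eps))(j-i)}\|v_i\|_i$.

\noindent If $v_j\in\ck^s_j$, then $v_i\in\ck^s_i$ and $\|v_j\|_j\le e^{w_j-w_i-(\chi-O(\eps))(j-i)}\|v_i\|_i$.
\item Iterate two $u$-planes contained in $\ck^u_i$, one by each cocycle. If the iterates are the graphs of $\Phi_k,\Phi'_k\colon E^u_k\to E^s_k$, then in adapted norms
$$\|\Phi_{k+1}-\Phi'_{k+1}\|\le e^{-\chi}\|\Phi_k-\Phi'_k\|+O(1)\|B_k-B'_k\|.$$
\end{enumerate}
\end{Lemma}

\begin{proof}
It suffices to consider one step. The perturbation changes each component of $Df\,v$ by at most $\eps\|v\|$, which gives (1). In block form, $B_k$ acts on graphs by $\Phi\mapsto(B_{su}+B_{ss}\Phi)(B_{uu}+B_{us}\Phi)^{-1}$. On $\{\|\Phi\|\le1\}$ this map has Lipschitz constant $e^{-2\chi+O(\eps)}$ in $\Phi$ and $O(1)$ in $B_k$.
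\end{proof}

Taking $B'_k=Df(f^kx)$ and $\Phi'_k=0$ in (2) bounds the slope of a plane, or of a vector, in the unstable cone. The next lemma compares the cones of two points whose weights may be unrelated.

\begin{Lemma}\label{overlap}
Suppose that a cocycle follows two points $x,x'$ on $[i,j]$, possibly with different origins of time. Suppose that at times $i$ and $j$ the adapted norms of both points are within a factor $\Theta$ of $|\cdot|$, and that $e^{\chi(j-i)}>49\Theta^{12}$. Then no nonzero solution lies in the unstable cone of $x$ at time $i$ and in the stable cone of $x'$ at time $j$.
\end{Lemma}

\begin{proof}
Let $B=B_{j-1}\cdots B_i$ have singular values $s_1\ge s_2\ge\cdots$. Lemma~\ref{cones} and the min-max principle give $s_u/s_{u+1}\ge\Theta^{-4}e^{\chi(j-i)}$.

Let $v\ne0$ lie in the unstable cone of $x$, and let $E=B^{-1}E^s_j$. Vectors $v'\in E$ have slope at most $1/2$ in $\ck^s_i$, so that
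$$\|v+v'\|\ge\max\{\|v\|-\tfrac12\|v'\|,\ \|v'\|-\|v\|\}.$$
It follows that $\|v\|+\|v'\|\le7\|v+v'\|$. In adapted norms, vectors of $E$ grow less than $v$ does. As $E+\mathbb Rv$ has codimension $u-1$, we get
$$s_u\le\|B|(E+\mathbb Rv)\|\le7\Theta^4|Bv|/|v|.$$
If $Bv$ lay in the stable cone of $x'$, the reversed argument would give $|Bv|/|v|\le7\Theta^4s_{u+1}$. The three inequalities are incompatible.
\end{proof}

By \eqref{norms}, the lemma applies when $n$ is large, $j-i\ge\sqrt\eps\,n$, and $[i,j]$ lies within $O(n)$ of both origins.

\subsection{Invariant manifolds and holonomy}

Choose $r_1>0$ so small that the cocycle of any pair in the \emph{tube} $\{z: d(f^kz,f^kx)\le r_1\lambda^k,\ k\ge0\}$ follows $x$ on $[0,\infty)$. This is possible by \eqref{norms}.

\begin{Lemma}\label{stable}
Each $x\in P$ is the center of a disk $W^s(x)$ tangent to $E^s$ and contained in its tube. These disks have uniform size, are uniformly $C^{1+\alpha}$, and depend continuously on $x$. Moreover:
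\begin{enumerate}
\item The chords and tangent spaces of $f^kW^s(x)$ lie in $\ck^s_k$. The maps $f^k|W^s(x)$ have uniformly bounded volume distortion, and
$$d(f^kz,f^kz')\le Ce^{w_k}\lambda^{3k}d(z,z')\quad\text{for }z,z'\in W^s(x),\ k\ge0.$$
\item Let $z\in W^s(x)$, and let $z'$ be a point of the tube close to $x$. If $f^mz,f^mz'\in W^s(x')$ for some $x'\in P$ and $m\in\ZZ$, then $z'\in W^s(x)$.
\end{enumerate}
Only the inequalities \eqref{block} with $i,j\ge0$ are needed.
\end{Lemma}

\begin{proof}
In exponential charts along the orbit, cut off the nonlinear part of $f$ between the radii $r_1\lambda^k$ and $2r_1\lambda^k$. For small $r_1$ its adapted Lipschitz constant is at most $\eps$. In the norms $e^{-w_k}\|\cdot\|_k$ the linear parts are uniformly hyperbolic. By the Hadamard--Perron theorem \cite[\S5]{HPS}, the points whose forward orbits are bounded in these norms form a $C^1$ graph over $E^s$.

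By Lemma~\ref{cones}, a solution is bounded in these norms exactly when it stays in the stable cones. This gives the cone property and the contraction in (1). In particular, a disk of uniform size in the graph is not affected by the cut-off. The reversed form of Lemma~\ref{cones}(2) bounds the angle between the tangent spaces at $f^kz$ and $f^kz'$ by $C\beta^kd(z,z')^\alpha$. This gives the regularity and the distortion bound.

In (2), the chords of $z,z'$ eventually lie in the stable cones of $x'$. By Lemma~\ref{overlap} on $[n,2n]$, with $n\to\infty$, they lie in those of $x$. So the orbit of $z'$ is bounded in the rescaled norms, and $z'\in W^s(x)$. In particular $W^s(x)$ does not depend on the splitting and weight chosen for $x$. Finally, the contraction in (1) passes to limits of triples and implies boundedness in the rescaled norms. This proves continuity.
\end{proof}

Given $p\in P$, use exponential coordinates at $p$ with axes $E^u,E^s$, projections $\pi^u,\pi^s$, and the maximum of the norms of the two components. Fix $0<\theta\le1/20$ so that the cones
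$$\ck^u=\{|\pi^sv|\le\theta|\pi^uv|\},\qquad\ck^s=\{|\pi^uv|\le\theta|\pi^sv|\}$$
are contained in the cones $\ck^u_0,\ck^s_0$ of all points of $P$ near $p$.

A \emph{box} at $p$ is a closed ball $Q$ of small radius $\rho$ for this norm. A \emph{$u$-graph} is the graph of a $\theta$-Lipschitz $C^1$ map $\pi^uQ\to\pi^sQ$, and \emph{$s$-graphs} are defined likewise. Once a box is fixed, $W^s(x)$ and $W^u(x)$ denote the parts of these disks in $Q$, for $x\in P\cap\frac14Q$. They are $s$-graphs and $u$-graphs. By Lemma~\ref{stable}(2), two of the same kind are equal or disjoint.

\begin{Lemma}\label{holonomy}
Let $\phi$ be the holonomy along the disks $W^s(x)$, $x\in P\cap\frac14Q$, between two $u$-graphs $\gamma,\gamma'$. Then $\leb_{\gamma'}(\phi E)\le C\leb_\gamma(E)$ for every Borel set $E$ in its domain, with $C$ independent of $\gamma,\gamma'$.
\end{Lemma}

\begin{proof}
We may assume that $E$ is compact. Fix a large $k$. For $z\in E\cap W^s(x)$, put
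$$T_z=\{z': d(f^iz',f^ix)\le r_1\lambda^i,\ 0\le i\le k\},\qquad J_z=|\det Df^k|E^u_0|,\qquad r_z=e^{w_k}\lambda^{2k},$$
using the splitting and weight of $x$. By Lemma~\ref{cones}(2), the tangent planes and chords of $f^i(T_z\cap\gamma)$ and of $f^i(T_z\cap\gamma')$ make an angle at most $C\beta^i$ with $E^u_i$. So on both sets the Jacobian of $f^k$ is comparable to $J_z$, and each image is a nearly flat graph over a subset of $E^u_k$.

Let $V_z\subset\gamma$ be the preimage of the ball of radius $r_z$ around $f^kz$ in $f^k\gamma$. Vectors tangent to $T_z\cap\gamma$ satisfy $|v_i|\le Ce^{O(\eps)k-w_k}|v_k|$ for $i\le k$. Applying this to paths from $z$, up to their first exit from $T_z$, we find that $V_z\subset T_z$ and that $\diam f^iV_z=o(\lambda^k)$ uniformly in $i\le k$. In particular $V_z$ does not reach $\partial\gamma$, and $\leb_\gamma(V_z)\ge C^{-1}r_z^u/J_z$.

By Vitali's lemma there is a disjoint subfamily such that every $V_{z'}$ meets a selected $V_z$ with $r_{z'}\le2r_z$. Lemma~\ref{stable}(1) then gives $\phi z'\in T_z$ and $d(f^k\phi z',f^kz)\le4r_z$. The points of $\gamma'$ with these two properties have measure at most $Cr_z^u/J_z$. Summing over the selected $z$ bounds $\leb_{\gamma'}(\phi E)$ by $C$ times the measure of the $\lambda^k$-neighborhood of $E$ in $\gamma$. Now let $k\to\infty$.
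\end{proof}

\subsection{Gluing orbits}

\begin{Lemma}\label{glue}
\begin{enumerate}
\item For each $\ell$ there is $\ell'$ such that, if $x,q\in P(\eps,\ell)$ are close enough, then the point $W^u(x)\cap W^s(q)$ lies in $P(O(\eps),\ell')$.
\item For each $\ell_0$ there is $\ell_1$ with the following property. For every $\ell$ there is $n_0$ such that, if $n\ge n_0$ and
$$q\in P(\eps,\ell_0),\qquad f^ny\in P(\eps,\ell),\qquad d(f^ky,f^kq)\le\lambda^{n-k}\ \text{ for all }k\le n,$$
then $y\in P(O(\sqrt\eps),\ell_1)$.
\end{enumerate}
\end{Lemma}

It is essential in (2) that $\ell_1$ does not depend on $\ell$.

\begin{proof}
(1) The derivative along the orbit of this point follows $x$ on $(-\infty,0]$ and $q$ on $[0,\infty)$. At time $0$, the tangent spaces of $W^u(x)$ and $W^s(q)$ lie in the corresponding cones of both points. By Lemmas~\ref{cones} and~\ref{stable} their iterates stay in the cones. Use the weight of $x$ for $k\le0$ and that of $q$ for $k\ge0$, and apply Lemma~\ref{cones}(1) and \eqref{norms}.

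(2) Let $E^u_k\oplus E^s_k$ be the splitting at $f^ky$ provided by $f^ny$, and let $w'$ be the weight of $f^ny$. For $k\le(1-\sqrt\eps)n$ we have $n-k\ge\sqrt\eps\max\{n,|k|\}$. So for large $n$ the derivative along the orbit of $y$ follows $q$ on $(-\infty,(1-\sqrt\eps)n]$.

Put $m=(1-2\sqrt\eps)n$. Lemma~\ref{overlap} on $[m,(1-\sqrt\eps)n]$ shows that $E^s_k$ lies in the stable cone of $q$ for all $k\le m$. The same lemma on $[2k,k]$, with $k\to-\infty$, shows that $E^u_k$ lies in the unstable cone of $q$ for all $k\le m$. Hence \eqref{block} holds for $y$ when $i,j\le m$, with the weight $w$ of $q$, with $O(\eps)$ in place of $\eps$, and with a constant $\ell_1$ independent of $\ell$.

Redefine $w_k=w_m$ for $m\le k\le n$, and $w_k=w_m+w'_{k-n}$ for $k\ge n$. If $s=\max\{i,j\}>m$, cut the interval between $i$ and $j$ at $m$ and $n$. The middle part costs a factor at most $e^{2L(n-m)}$, and the last part at most $\ell e^{2\eps s}$. As $s\ge n/2$, their product is at most $e^{O(\sqrt\eps)s}$ once $n$ is large.
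\end{proof}

\section{Partition on a reference rectangle}\label{s.rect}

Fix a block $P$, a \emph{non-periodic} point $p\in P$, a box $Q$ at $p$, and a nonempty compact set $A\subset P\cap\frac14Q$. The least $n\ge1$ with $f^nQ\cap Q\ne\emptyset$ is denoted by $n_\rho$; it tends to infinity as $\rho\to0$. We take $\rho$ small, independently of $A$. In this section $C$ depends on neither $\rho$ nor $A$.

\subsection{Links}

Write $\lambda_{k,n}=\lambda^{\min\{k,n-k\}}$.

\begin{Definition}
A \emph{link} of length $n\ge1$ is a triple $e=(x,y,n)$ with $x,y\in A$ and $f^nx,f^{-n}y\in Q$, such that $f^{-n}y$ belongs to the tube
$$T_e=\{z: d(f^kz,f^kx)<\sqrt\rho\,\lambda_{k,n}\text{ for }0\le k\le n\}.$$
Its \emph{strip} is $Q_e=T_e\cap Q\cap f^{-n}Q$.
\end{Definition}

\begin{Lemma}\label{link}
Let $e$ be a link of length $n$.
\begin{enumerate}
\item Let $(v_k)$ solve the cocycle of a pair in $T_e$. If $v_0\in\ck^u$, then $|\pi^sv_n|\le\frac\theta2|\pi^uv_n|$ and $|v_k|\le C\lambda^{2(n-k)}|v_n|$. The reversed statement holds if $v_n\in\ck^s$.
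\item The map $\Psi(z)=(\pi^uf^nz,\pi^sz)$ is a diffeomorphism from $Q_e$ onto $Q$. The map $\Psi(z)\mapsto(\pi^uz,\pi^sf^nz)$ is $\theta$-Lipschitz on $Q$ and takes values in $\frac12Q$.
\end{enumerate}
Moreover, if $z,z'$ pass successively through the tubes of the same links, of total length $n$, then
\begin{equation}\label{cross}
d(f^kz,f^kz')\le C\lambda^k|\pi^s(z-z')|+C\lambda^{n-k}|\pi^u(f^nz-f^nz')|,\qquad0\le k\le n.
\end{equation}
\end{Lemma}

\begin{proof}
For $k\le(1-\sqrt\eps)n$ we have $\lambda_{k,n}\le\lambda^{\sqrt\eps k}$. So the cocycle follows $x$ on $[0,(1-\sqrt\eps)n]$, with adapted errors at most $C\rho^{\alpha/2}$. Likewise it follows $y$, placed at time $n$, on $[\sqrt\eps\,n,n]$.

Let $v_0\in\ck^u$. By Lemma~\ref{overlap} on $[\sqrt\eps\,n,2\sqrt\eps\,n]$, the vector $v_k$ lies in the unstable cone of $y$ for $k\ge2\sqrt\eps\,n$. Since weights are nonpositive, Lemma~\ref{cones}(1) gives $|v_k|\le C\lambda^{3(n-k)}|v_n|$ for these $k$. For smaller $k$ we lose at most a factor $Ce^{2L\sqrt\eps n}$, which still gives the stated bound. By Lemma~\ref{cones}(2) and the continuity of the splitting on $P$, the slope of $v_n$ tends to zero with $\rho$. This proves (1).

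As $C\lambda^{n_\rho}\le1$, item (1) holds along any succession of links, with $\lambda$ in place of $\lambda^2$. Each solution is then uniquely a sum $v'+v''$ of solutions with $\pi^sv'_0=0$ and $\pi^uv''_n=0$. We have $|v'_n|=|\pi^uv_n|$ and $|v''_0|=|\pi^sv_0|$. This gives \eqref{cross}, and also
\begin{equation}\label{lip}
\max\{|\pi^uv_0|,|\pi^sv_n|\}\le\theta\max\{|\pi^uv_n|,|\pi^sv_0|\}.
\end{equation}

Thus $\Psi$ is an injective local diffeomorphism on $T_e$. The set $\Psi(T_e)\cap Q$ is open in $Q$ and contains $\Psi(x)$. It is also closed: by \eqref{cross} its preimage satisfies $d(f^kz,f^kx)\le C\rho\lambda_{k,n}$, so it stays away from $\partial T_e$. Hence $\Psi(T_e)\supset Q$. The Lipschitz bound is \eqref{lip}. Comparing with $x$ and with $f^{-n}y$ gives $|\pi^uz|,|\pi^sf^nz|\le\rho/4+2\theta\rho\le\rho/2$ whenever $\Psi(z)\in Q$. In particular $T_e\cap\Psi^{-1}Q=Q_e$.
\end{proof}

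By \eqref{cross}, any two points of a strip satisfy
\begin{equation}\label{close}
d(f^kz,f^kz')\le C\rho\,\lambda_{k,n},
\end{equation}
which is much less than the width of the tube. So two strips of the same length are equal or disjoint. By the compactness of $A$, there are finitely many strips of each length.

By Lemma~\ref{link}(2) and the contraction principle, the \emph{push-forward} $f^n(\gamma\cap Q_e)$ of a $u$-graph $\gamma$ is a $u$-graph. Likewise the \emph{pull-back} $Q_e\cap f^{-n}\gamma$ of an $s$-graph $\gamma$ is an $s$-graph.

\subsection{Product structure}

A \emph{forward itinerary} is either an infinite sequence of links, or a finite (possibly empty) sequence of links followed by a point $x\in A$. Its \emph{stable leaf} is the set of points that pass successively through the strips and, in the finite case, then land on $W^s(x)$. In the finite case the leaf is an $s$-graph. In the infinite case, \eqref{cross} shows that it is the uniform limit of the pull-backs of any $s$-graph through the first $m$ links.

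Let $\Gamma^s$ be the family of stable leaves. Define $\Gamma^u$ in the same way, by backward itineraries, and put
$$\Lambda=\big(\textstyle\bigcup\Gamma^u\big)\cap\big(\bigcup\Gamma^s\big).$$
Then $A\subset\Lambda$, and Lemma~\ref{link}(2) gives $\Lambda\subset\frac12Q$.

\begin{Lemma}\label{reg}
The leaves are uniformly $C^{1+\alpha}$ graphs. Let $G,G'\subset\ck^u$ be $u$-planes at points $z,z'$, and let $k\ge0$.
\begin{enumerate}
\item If $z,z'$ lie on one stable leaf, then
$$d(f^kz,f^kz')\le C\lambda^kd(z,z'),\qquad\angle(Df^kG,Df^kG')\le C\beta^k.$$
\item If $z,z'$ lie on one unstable leaf $\gamma$, then
$$d(f^{-k}z,f^{-k}z')\le C\lambda^kd(z,z'),\qquad\angle(Df^{-k}T_z\gamma,Df^{-k}T_{z'}\gamma)\le C\beta^kd(z,z')^\alpha.$$
\item If $z,z'$ pass through the same strips, of total length $n$, then the Jacobians of $Df^n|G$ and $Df^n|G'$ differ by at most a factor $C$.
\end{enumerate}
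\end{Lemma}

\begin{proof}
The bounds on distances follow from Lemmas~\ref{link}(1) and~\ref{stable}(1).

Let $J$ be the set of times at which the pieces of the itinerary begin or end. Let $t_k$ be the angle at time $k$ between two iterated planes in the unstable cones. We apply Lemma~\ref{cones}(2) with the norms of $x$ on the first half of each link $(x,y,n)$, and with those of $y$ on the second half. On an unbounded piece we use the norms of its point of $A$. The planes lie in the required cones by the proof of Lemma~\ref{link}.

Passing between angles and adapted distances at time $i$ costs a factor $Ce^{O(\eps)\dist(i,J)}$. On a half-link of length $h\ge n_\rho/2$ the total factor is therefore at most $Ce^{O(\eps)h-\chi h}\le\lambda^{2h}$. Hence, for $m\le k$,
\begin{equation}\label{angle}
t_k\le C\lambda^{k-m}e^{O(\eps)\dist(m,J)}t_m+C\sum_{m\le i<k}\lambda^{k-i}e^{O(\eps)\dist(i,J)}d(f^iz,f^iz')^\alpha.
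\end{equation}

Item (1) follows since $\dist(i,J)\le i$. In (3) we have $\dist(i,J)\le\min\{i,n-i\}$. Then \eqref{cross} and \eqref{angle} give $t_k\le C(\beta^k+\beta^{n-k})$, which has bounded sum.

For (2) with a finite itinerary, let $m\to-\infty$. For an infinite itinerary, apply \eqref{angle} to the push-forwards of a constant graph, for which the initial angle is zero. They satisfy (2) with uniform constants, so they converge in $C^1$ by the Arzel\`a--Ascoli theorem, and (2) passes to the limit. The case $k=0$ is the $C^{1+\alpha}$ bound.
\end{proof}

\begin{Lemma}
$\Gamma^s$ and $\Gamma^u$ are continuous families, and $\Lambda$ has a product structure.
\end{Lemma}

\begin{proof}
Suppose that $\gamma,\gamma'\in\Gamma^s$ meet at $z$. Each $z'\in\gamma'$ stays within $C\rho\lambda^k$ of the orbit of $z$. That orbit lies in $\frac12Q$ at the end of each link of $\gamma$, so $z'$ passes through all the strips of $\gamma$. If the itinerary of $\gamma$ is infinite, this gives $\gamma'\subset\gamma$, and so $\gamma'=\gamma$. The same holds if the itinerary of $\gamma'$ is infinite. If both are finite, then $z'\in\gamma$ by Lemma~\ref{stable}(2). Thus leaves are equal or disjoint.

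Given a sequence of leaves $\gamma_m$, a diagonal argument leaves two cases. In the first, every strip of the itinerary eventually stabilizes. Then $\gamma_m$ converges to the leaf of the limit itinerary, by \eqref{cross}.

In the second case finitely many strips stabilize. They are followed by a point $x_m$, or by a link $(x_m,y_m,n_m)$ with $n_m\to\infty$, where $x_m\to x\in A$. The tube of such a link contains $W^s(x_m)$, so by \eqref{cross} its strip lies within $C\lambda^{n_m}$ of $W^s(x_m)$. Hence $\gamma_m$ converges to a pull-back of $W^s(x)$.

The convergence is $C^1$ by Lemma~\ref{reg}. Finally, every $u$-graph meets every $s$-graph transversally in one point.
\end{proof}

\subsection{The partition}

A \emph{code} for a point $z$ is a nonempty set $J\subset\ZZ$ such that:
\begin{itemize}
\item for consecutive $i<j$ in $J$, the point $f^iz$ lies in a strip of length $j-i$;
\item if $i=\max J$ exists, then $f^iz\in W^s(x)$ for some $x\in A$;
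\item if $i=\min J$ exists, then $f^iz\in W^u(y)$ for some $y\in A$.
\end{itemize}
Thus $f^iz\in\Lambda$ if and only if $i$ belongs to some code for $z$. The next lemma is the main point of the construction.

\begin{Lemma}\label{union}
The union of two codes for $z$ is a code for $z$.
\end{Lemma}

\begin{proof}
An extremum of $J\cup J'$ is an extremum of one of the two codes, so only the first condition needs proof. Let $i<j$ be consecutive in $J\cup J'$, and put $n=j-i$. If $i$ and $j$ belong to the same code there is nothing to prove. So assume that $i\in J\setminus J'$ and $j\in J'\setminus J$.

Let $i'\le\infty$ be the successor of $i$ in $J$. Since $i<j<i'$ are visits to $Q$, both $n$ and $i'-j$ are at least $n_\rho$. By \eqref{close} or Lemma~\ref{stable}, the piece of $J$ beginning at $i$ provides $x\in A$ with
$$d(f^{i+k}z,f^kx)\le C\rho\,\lambda_{k,i'-i}\le C\rho\,\lambda_{k,n},\qquad0\le k\le n.$$
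At $k=n$ the first bound is at most $C\rho\lambda^{n_\rho}$. As $f^jz\in\frac12Q$, we get $f^nx\in Q$.

In the same way, the piece of $J'$ ending at $j$ provides $y\in A$ with $f^{-n}y\in Q$ and $d(f^{i+k}z,f^{k-n}y)\le C\rho\lambda_{k,n}$. Since $2C\rho<\sqrt\rho$, the triple $(x,y,n)$ is a link, and its strip contains $f^iz$.
\end{proof}

From now on $R\le\infty$ is the first return time to $\Lambda$.

\begin{Proposition}\label{markov}
The set $\{z\in\Lambda: R(z)<\infty\}$ is a disjoint union of $s$-subsets $\Lambda_i$. On each of them $R$ is a constant $R_i$, the image $f^{R_i}\Lambda_i$ is a $u$-subset, and the inclusions in {\rm(P$_1$)} hold.
\end{Proposition}

\begin{proof}
For a link $e$ of length $n$, put $\Lambda_e=\Lambda\cap Q_e\cap f^{-n}\Lambda$. Pull-back by $e$ maps $\Gamma^s$ into itself, and push-forward maps $\Gamma^u$ into itself. So $\Lambda_e$ is the $s$-subset defined by the pull-backs, $f^n\Lambda_e$ is the $u$-subset defined by the push-forwards, and the inclusions hold.

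If $R(z)=n<\infty$, then by Lemma~\ref{union} the times $0$ and $n$ are consecutive in a code for $z$. Thus $z\in\Lambda_e$ for a link $e$ of length $n$. We claim that $R=n$ on all of $\Lambda_e$.

Suppose that $z'\in\Lambda_e$ returns earlier. By Lemma~\ref{union} it passes through two or more strips of total length $n$. Pull $\gamma^s(f^nz)$ back through these strips, and let $z''$ be the intersection of the result with $\gamma^u(z)$. Then $z''\in\Lambda$ and $R(z'')<n$. By \eqref{cross} for $z',z''$, we also have $z''\in Q_e$. So $z''$ lies on the pull-back of $\gamma^s(f^nz)$ by $e$, which is $\gamma^s(z)$. Hence $z''=z$, a contradiction.

Since strips of equal length are equal or disjoint, the distinct sets $\Lambda_e$ obtained in this way are disjoint.
\end{proof}

\section{Tail of recurrence times}\label{s.tail}

We now choose $A$. Start with a block $P_0=P(\eps,\ell_0)$, and let $\eps_1=O(\eps)$ be the parameter in Lemma~\ref{glue}(1). Let $P_1$ be the block produced from $P(\eps_1,\ell_0)$ by the reversed form of Lemma~\ref{glue}(2). Let $P_2$ be the block produced from $P_1$ by Lemma~\ref{glue}(2). We may assume that $P_0\subset P_1\subset P_2$. The first parameter of $P_2$ is $O(\eps^{1/4})$, so the previous sections apply to $P_2$ when $\eps$ is small.

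Let $p\in P_0$ be non-periodic, and let $Q$ be a box at $p$ as in Section~\ref{s.rect}, for the block $P_2$. Let $\mu$ be any ergodic hyperbolic SRB measure with
\begin{equation}\label{charge}
\mu(P_0\cap\tfrac18Q)>0.
\end{equation}
We build $\Lambda$ from the set
$$A=\supp\big(\mu|(P_2\cap\tfrac14Q)\big).$$

Fix $P=P(\eps,\ell)$, with $\ell$ arbitrary. From now on constants may depend on all these choices. Let $X$ be the invariant set of Lyapunov regular points whose visits to $P$ all lie in $\supp(\mu|P)$, and whose visits to $P_2\cap\frac14Q$ all lie in $A$. Then $\mu(X)=1$.

\begin{Proposition}\label{key}
There are $C,c>0$ such that, for all $\gamma\in\Gamma^u$ and $k\ge1$,
$$\leb_\gamma\{x\in X\cap\Lambda: N_R(x)\ge k\}\le Ce^{-ck}.$$
\end{Proposition}

For $y\in P$, let $W^u_r(y)$ be the open ball of radius $r$ around $y$ in its local unstable manifold. We first show that a definite part of this ball soon reaches the middle of $Q$.

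\begin{Lemma}\label{holes}
For each small $r>0$ there are $m_1\ge1$ and $c>0$ such that, for every $y\in\supp(\mu|P)$, the set
$$H(y)=\{z\in W^u_r(y): f^mz\in P_1\cap\tfrac16Q\text{ for some }1\le m\le m_1\}$$
has measure at least $c$ in $W^u_r(y)$.
\end{Lemma}

\begin{proof}
By compactness it suffices to work near one point $y_0\in\supp(\mu|P)$. Take a box $Q'$ at $y_0$ for the block $P$, of size much smaller than $r$. By ergodicity and \eqref{charge}, there are arbitrarily large $m$ for which
$$Y=P\cap\tfrac14Q'\cap f^{-m}(P_0\cap\tfrac18Q)$$
has positive $\mu$-measure. As $\mu$ is SRB, $Y$ has positive volume in $W^u(y_1)$ for some $y_1\in Y$. By Lemma~\ref{holonomy}, the points $z=W^u(y)\cap W^s(q)$, $q\in Y$, fill a subset of $W^u_r(y)$ whose measure is bounded below, uniformly in $y\in P\cap\frac14Q'$.

Each such $z$ lies in $P(\eps_1,\ell')$ by Lemma~\ref{glue}(1). Also $f^mq\in P_0$, and $d(f^kz,f^kq)\le\lambda^k$ for $k\ge0$. If $m$ was chosen large, the reversed form of Lemma~\ref{glue}(2) gives $f^mz\in P_1$, and clearly $f^mz\in\frac16Q$.
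\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
For $t\ge0$ put
$$X_t=\{x\in X\cap\Lambda\cap\gamma: f^tx\in P,\ R(x)>t\}.$$
For $x\in X_t$, define the \emph{pre-balls} $V_t(x,r)=f^{-t}W^u_r(f^tx)$. They and $\gamma$ are pieces of the unstable manifold of $x$. The pre-ball has radius at most $Cr$ in that manifold, and $x\in\frac12Q$. So $V_t(x,r)\subset\gamma$ for all $r\le r_2$, where $r_2>0$ is a constant.

By Lemma~\ref{stable}, $f^t$ has bounded distortion on these pre-balls. Moreover, for $s\le t$ the set $f^sV_t(x,r)$ has diameter at most $C_0r\lambda^{t-s}$ in $f^s\gamma$. Fix $r$ with $(2+2C_0)r\le\min\{r_2,1\}$.

Choose a maximal set $I_t\subset X_t$ whose image is $2r$-separated in $f^t\gamma$. Let $\mathcal V$ be the indexed family of all $V=V_t(x,2r)$ with $t\ge0$ and $x\in I_t$, and write $t(V)=t$. Those with $t(V)=t$ cover $X_t$. Therefore
$$N_R\le\mathcal N:=\sum_{V\in\mathcal V}1_V\quad\text{on }X\cap\Lambda\cap\gamma.$$
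To $V=V_t(x,2r)$ we attach the \emph{hole} $\omega(V)=f^{-t}H(f^tx)\subset V_t(x,r)$. By Lemma~\ref{holes} and bounded distortion, $\leb_\gamma(V)\le C\leb_\gamma(\omega(V))$.

We claim that the holes overlap with bounded multiplicity. Holes of the same time are disjoint. Suppose that $z$ lies in a hole of time $t$ and in $V_{t'}(x',r)$, where $x'\in I_{t'}$ and $t'\ge t+m_1+n_0$. Take $1\le m\le m_1$ with $q=f^{t+m}z\in P_1\cap\frac16Q$. Put $y=f^{t+m}x'$ and $n=t'-t-m\ge n_0$. Then
$$f^ny\in P,\qquad d(f^ky,f^kq)\le\lambda^{n-k}\quad\text{for all }k\le n.$$
If $n_0$ is large, Lemma~\ref{glue}(2) gives $y\in P_2\cap\frac14Q$. Since $x'\in X$, it follows that $y\in A\subset\Lambda$. This contradicts $R(x')>t'$. So each point lies in at most $m_1+n_0$ holes.

If $V'\in\mathcal V$ meets $V=V_t(x,2r)$ and $t(V')\ge t$, then $V'\subset V_t(x,(2+2C_0)r)$. Comparing each $V'$ with its hole, we obtain a constant $C_1$ such that
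\begin{equation}\label{packing}
\sum_{\substack{V'\cap V\ne\emptyset\\ t(V')\ge t(V)}}\leb_\gamma(V')\le C_1\leb_\gamma(V),\qquad\sum_{V\in\mathcal V}\leb_\gamma(V)\le C_1.
\end{equation}

Now expand $\mathcal N^k$ and order the factors by their times. This gives
$$\int\mathcal N^k\,d\leb_\gamma\le k!\sum\leb_\gamma(V^{(k)}),$$
where the sum is over chains $V^{(1)},\dots,V^{(k)}$ with nondecreasing times in which consecutive terms meet. Summing over $V^{(k)},\dots,V^{(1)}$ in this order and using \eqref{packing}, we get the bound $k!\,C_1^k$. Hence $\int e^{\mathcal N/(2C_1)}d\leb_\gamma$ is bounded, and Markov's inequality finishes the proof.
\end{proof}

\section{Gibbs-Markov-Young structure}\label{s.gmy}

\subsection{Regularity and the invariant measure}

We return for a moment to the general setting of Section~\ref{s.rect}. The symbol $\asymp$ means equality up to a uniformly bounded factor. Consider the following condition.
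\begin{itemize}
\item[$(*)$] The disks $W^s(x)$ of the points $x\in A$ that visit $\Lambda$ with positive upper frequency cut some $u$-graph in a set of positive measure.
\end{itemize}

\begin{Proposition}\label{gmy}
If $(*)$ holds, then $\Lambda$ is a GMY structure and $R$ is integrable. Its SRB measure $\mu_\Lambda$ is ergodic and hyperbolic. Moreover:
\begin{enumerate}
\item $\leb_\gamma(E)\asymp\mu_\Lambda(E\cap\Lambda)$ for all $u$-graphs $\gamma$ and all Borel unions $E$ of stable leaves;
\item $\mu_\Lambda|\Lambda$ is $\asymp$ to the product of its projections to $\Gamma^u$ and $\Gamma^s$.
\end{enumerate}
In particular, the conditional measures of $\mu_\Lambda|\Lambda$ on leaves $\gamma\in\Gamma^u$ are $\asymp\leb_\gamma|\Lambda$.
\end{Proposition}

\begin{proof}
Properties (P$_2$), (P$_3$) and (P$_4$)(a) follow from Lemma~\ref{reg}.

By Proposition~\ref{markov}, the return times of a point depend only on its stable leaf. Let $S$ be the union of all stable leaves, $S_\infty$ the union of those that return infinitely often, and $S_0$ the union of those that never return. The leaves in $S_0$ have the form $W^s(x)$ with $x\in A$.

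For a word $\mathbf i=i_1\dots i_m$, let $\mathbf iE$ be the pull-back of $E$ through the strips of $\Lambda_{i_1},\dots,\Lambda_{i_m}$. Let $\gamma_{\mathbf i}$ be the push-forward of a $u$-graph $\gamma$ through the same strips. By Lemma~\ref{reg}(3) there are numbers $J_{\mathbf i}$, independent of $\gamma$, such that
\begin{equation}\label{cyl}
\leb_\gamma(\mathbf iE)\asymp J_{\mathbf i}^{-1}\leb_{\gamma_{\mathbf i}}(E),\qquad J_{\mathbf{ij}}\asymp J_{\mathbf i}J_{\mathbf j}.
\end{equation}

By $(*)$ and Lemma~\ref{holonomy}, $\leb_\gamma(S_\infty)$ is bounded below on all $u$-graphs. This gives (P$_0$). Suppose that $S_0$ had positive measure on one $u$-graph. By the same lemma its measure would be bounded below on all of them. By \eqref{cyl}, a fixed proportion of each set $\gamma\cap\mathbf iS$ would then have no further return, and $S_\infty$ would be null. So $S_0$ is null on every $u$-graph, and hence so is $S\setminus S_\infty=\bigcup_{\mathbf i}\mathbf iS_0$. This proves (P$_1$).

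Identify the leaves of $S_\infty$ with infinite words. Each $\leb_\gamma$ then induces a measure $m_\gamma$ on words, with $m_\gamma[\mathbf i]\asymp J_{\mathbf i}^{-1}$. These measures are uniformly equivalent, and $m_\gamma[\mathbf{ij}]\asymp m_\gamma[\mathbf i]\,m_\gamma[\mathbf j]$. By R\'enyi's classical argument there is an ergodic shift-invariant probability $\asymp m_\gamma$. Its natural extension is $\asymp$ to the product of its past and future marginals. Two-sided words determine points of $\Lambda$, so we obtain an ergodic $F$-invariant probability $\nu$ satisfying (1) and (2).

By $(*)$, the returns have positive upper frequency on a set of positive $\nu$-measure. Birkhoff's theorem then gives $\int R\,d\nu<\infty$. Let $\mu_\Lambda$ be the normalization of $\sum_jf^j_*(\nu|\{R>j\})$. It is ergodic, and its restriction to $\Lambda$ is a multiple of $\nu$, because $R$ is the first return time. By (P$_2$) and (P$_3$) it is hyperbolic, and our leaves are pieces of its Pesin manifolds. So it is an SRB measure.

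It remains to check (P$_4$)(b). Absolute continuity follows from (1). Also by (1), on every $\gamma\in\Gamma^u$ almost every point of $\Lambda$ lies on the stable manifold of a $\mu_\Lambda$-typical point. For holonomies along such manifolds, Pesin's absolute continuity theorem states that the Jacobian is the infinite product in (P$_4$)(b); see \cite[\S8.6]{BP}.
\end{proof}

\subsection{Proof of Theorem~\ref{A}}\label{ss.A}

By the choice of $\chi$, the Pesin blocks exhaust a set of full measure, so $\mu(P_0)>0$ for large $\ell_0$. Periodic points have measure zero. Choose a non-periodic $p\in\supp(\mu|P_0)$. Then \eqref{charge} holds, and we take $\Lambda$ as in Section~\ref{s.tail}. The rest of the proof uses only the setting of that section.

Since $\mu$ is SRB and $\mu(A)>0$, some $W^u(y)$ with $y\in A$ contains a set of positive volume of $\mu$-typical points of $A$. This gives $(*)$. By Proposition~\ref{gmy}(1), almost all of these points also lie in the basin of $\mu_\Lambda$. Hence $\mu=\mu_\Lambda$.

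The densities of an SRB measure on unstable manifolds are positive (\cite[Corollary 6.1.4]{LY}; see \cite{Br} for $C^{1+\alpha}$ maps). So $W^u(y)\subset\supp\mu$ for almost every $y\in A$, and by continuity for every $y\in A$. Taking push-forwards and limits gives $\Lambda\subset\supp\mu$.

Call $\gamma\in\Gamma^u$ \emph{good} if $\leb_\gamma(\Lambda\setminus X)=0$. By Proposition~\ref{gmy}, almost every point of $\Lambda$ lies on a good leaf. Integrating Proposition~\ref{key} gives item (1). Note also that
$$\leb_\gamma\{R>n\}\asymp\mu\{x\in\Lambda: R>n\}\quad\text{for all }\gamma\in\Gamma^u.$$

Almost every point can be written uniquely as $f^ix$ with $x\in\Lambda$ and $0\le i<R(x)$. Those with $i<R(x)-n$ have measure $\sum_{j\ge n}\mu\{x\in\Lambda: R>j\}$. Each visit to $P$ belongs to at most $n$ windows $[i,i+n)$. So the number of $i<R(x)-n$ with $N_n(f^ix)\ge k$ is at most $nN_R(x)$, and it is zero unless $N_R(x)\ge k$. Therefore
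$$\sum_{j\ge n}\mu\{x\in\Lambda: R>j\}\le\mu\{N_n<k\}+n\int_{\Lambda\cap\{N_R\ge k\}}N_R\,d\mu.$$
Item (2) now follows from item (1).

A typical point $x$ lands on good leaves at arbitrarily large times. So there are $m$ and a good leaf $\gamma$ with $f^{-m}\gamma\subset D$. If $z\in\gamma\cap\Lambda$ has $R(z)>n$ and $N_n(f^{-m}z)\ge k$, then $N_R(z)\ge k-m$. Item (3) follows from Proposition~\ref{key}.\qed

\section{Sets with a dominated splitting}\label{s.dom}

We prove Theorem~\ref{B}. Let $u=\dim E^{cu}$. Take $\chi$ so small that $\sigma$ and the domination constant are at most $e^{-3\chi}$. The splitting extends to the maximal invariant set $\tilde K$ of a small compact neighborhood of $K$. On $\tilde K$ the functions
$$g^s(x)=\log\|Df|E^{cs}_x\|,\qquad g^u(x)=-\log\|Df^{-1}|E^{cu}_{fx}\|$$
are continuous and satisfy $g^u-g^s\ge2\chi$. For $t=1,2,3$, let $\Pi_t$ be the compact set of points $x\in\tilde K$ such that
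$$\sum_{j=0}^{k-1}g^s(f^jx)\le-t\chi k\quad\text{and}\quad\sum_{j=1}^kg^u(f^{-j}x)\ge t\chi k\qquad\text{for all }k\ge1.$$
Then $\Pi_1\subset P_0:=P(\eps,1)$. Indeed, \eqref{block} holds for the weight with increments $w_{k+1}-w_k=g^s(f^kx)+\chi$ for $k\ge0$, and $w_{k+1}-w_k=g^u(f^kx)-\chi$ for $k<0$.

\subsection{The reference box}

Let $H_j\subset D$ be the set of points for which $j$ is a simultaneous hyperbolic time. We use \cite[Lemma 2.7 and Proposition 2.8]{ABV}, as recalled in \cite[\S2]{AL}. There is $\delta_1>0$ such that each $x\in H_j$, outside an exponentially small neighborhood of $\partial D$, has a neighborhood in $D$ which $f^j$ maps with bounded distortion onto a $cu$-disk of radius $\delta_1$ around $f^jx$.

By hypothesis, the measures $\frac1n\sum_{j=1}^nf^j_*(\leb_D|H_j)$ have a nonzero accumulation point $\eta$. It is supported in $\Pi_3\cap K$. Cover $f^jH_j$, away from the boundary, by such disks in such a way that the concentric disks of radius $\delta_1/4$ are disjoint. Bounded distortion then shows that $\eta$ gives mass at most $Cr^u$ to any ball of radius $r$. So $\eta$ has no atoms.

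The periodic points in $\Pi_3$ are hyperbolic, hence countable. Choose a non-periodic $p\in\supp\eta$, and a box $Q$ at $p$ as in Section~\ref{s.tail}. If $\rho$ is small, the following holds for $t=2,3$.
\begin{itemize}
\item[$(\dagger)$] Let $y\in\Pi_t\cap K\cap\frac14Q$, $z\in W^u(y)$, $x\in D$ and $m\ge0$. Suppose that $d(f^kz,f^{m+k}x)\le C\rho$ for all $k\ge0$. Then $f^{j-m}z\in\Pi_{t-1}$ whenever $j\ge m$ and $x\in H_j$.
\end{itemize}
Indeed, the orbit of $z$ lies in $\tilde K$. Along it, the values of $g^s$ and $g^u$ are within $\chi$ of their values along the past of $y$ and the future of $f^mx$.

\subsection{The measure and the tail}

By Fatou's lemma, there is a set of positive measure of points $x\in D$ for which the times $j$ with $x\in H_j$ and $f^jx\in\frac1{100}Q$ have positive upper frequency. At any large such time $m$, the disk $f^mD$ contains a $u$-graph through $f^mx$. Only countably many graphs arise in this way. After passing to a subset of positive measure, we may therefore fix $m$ and the graph $\gamma_1\subset f^mD$.

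For these $x$, the point $f^mx$ satisfies \eqref{block} for $i,j\ge0$. So it has a stable disk, which is an $s$-graph and meets $W^u(p)$ at a point $z\in\frac18Q$. By $(\dagger)$, the point $z$ belongs to $A'=\Pi_2\cap\frac18Q$ and visits $A'$ with positive upper frequency. By Lemma~\ref{stable}(2), $f^mx\in W^s(z)$. Thus $(*)$ holds for the rectangle built from $A'$.

Proposition~\ref{gmy} gives an ergodic hyperbolic SRB measure $\mu$ whose basin contains some of these points $z$. Their orbits are asymptotic to $K$, and $A'$ is compact. Hence $\supp\mu\subset K$ and $\mu(A')>0$. In particular \eqref{charge} holds. Sections~\ref{s.tail} and~\ref{ss.A} now give a GMY structure $\Lambda\subset K$ in the same box $Q$.

Take $P=P_0$, and choose $y\in\Pi_2\cap A$ such that $\gamma_0=W^u(y)$ is a good leaf. For $z\in\Lambda\cap\gamma_0$, let $x(z)\in D$ be defined by $f^mx(z)=\gamma^s(z)\cap\gamma_1$. By Proposition~\ref{gmy}(1), the map $z\mapsto x(z)$ changes measures by a bounded factor. By $(\dagger)$, if $R(z)>n$ and $h_n(x(z))\ge k$, then $N_R(z)\ge k-m$. So Proposition~\ref{key} gives the estimate of Theorem~\ref{B} on $\gamma_0$, and Proposition~\ref{gmy}(1) gives it on every leaf.\qed

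\begin{proof}[Proof of Corollary~\ref{C}]
By the Pliss lemma \cite[Lemma 3.1 and Corollary 3.2]{ABV}, there are $\theta_0>0$ and $\sigma<1$ such that each point with $\mathcal E\le n$ satisfies the condition on $E^{cu}$ for at least $\theta_0n$ times in $[1,n]$. After increasing $\sigma$, the condition on $E^{cs}$ always holds. Hence $\{h_n<\theta_0n\}\subset\{\mathcal E>n\}$, and the hypothesis of Theorem~\ref{B} is satisfied. Apply that theorem with $k=\lceil\theta_0n\rceil$.
\end{proof}

\section{Application to statistical properties}

Let $\Lambda$ be the structure constructed for Theorem~\ref{A}, and put
$$\ct(n)=\int_{\Lambda\cap\{R\ge n\}}R\,d\mu.$$
The bound $\leb_\gamma\{R>n\}=O(n^{-a-1})$ is equivalent to $\ct(n)=O(n^{-a})$.

On $\Lambda$ we evaluate projective observables using the tangent spaces of the leaves, which agree almost everywhere with the Oseledets spaces. Let $\varphi$ be a H\"older projective observable. By Lemma~\ref{reg} and its reversed form, there is $\beta_1<1$ such that, for $x,x'\in\Lambda$,
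\begin{equation}\label{holder}
|\varphi(f^kx)-\varphi(f^kx')|\le C\beta_1^{|k|}\quad\text{if }x'\in\gamma^s(x),\ k\ge0,\ \text{ or }\ x'\in\gamma^u(x),\ k\le0.
\end{equation}

\subsection{Long excursions}

We show that long excursions are detected by an observable of arbitrarily small mean. Arguments of Pliss type which locate Pesin blocks in a similar way appear in \cite{BCS}.

\begin{Lemma}\label{detect}
There is $\kappa>0$ with the following property. For every $\eta>0$ there are a smooth projective observable $0\le\varphi\le1$ with $\int\varphi\,d\mu\le\eta$, and $c>0$, such that
$$\mu\{x\in\Lambda: R=n,\ S_n\varphi<\kappa n\}=O(e^{-cn}).$$
If the splitting is continuous on $\supp\mu$, we may take $\varphi\in C^\infty(M)$.
\end{Lemma}

\begin{proof}
Put $s=\eps/(4L)$ and $\kappa=s/16$. The condition
$$\max\{\|Df^m|E^s\|,\ \|(Df^m|E^u)^{-1}\|\}\ge e^{-\chi m}$$
defines a closed subset of $\widehat M$, or of $\supp\mu$ in the continuous case. Its measure tends to zero as $m\to\infty$. For large $m$, choose a smooth $0\le\varphi\le1$ equal to $1$ on this set, with $\int\varphi\,d\mu<\min\{\eta,s/2\}$.

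Cut $[i,j)$ into blocks of length $m$ in the $m$ possible ways, and average. This gives
$$\log\|Df^{j-i}|E^s_{f^iy}\|\le-\chi(j-i)+2L\sum_{k=i}^{j-1}\varphi(f^ky)+3Lm,$$
and the same bound for $\log\|(Df^{j-i}|E^u_{f^iy})^{-1}\|$. Consequently, if
\begin{equation}\label{max}
\sum_{|k|\le r}\varphi(f^ky)\le s(2r+1)+C\quad\text{for all }r\ge0,
\end{equation}
then $y\in P(\eps,\ell)$ with $w\equiv0$, where $\ell$ depends only on $m$ and $C$.

By Birkhoff's theorem and \eqref{holder}, there is a set $Y^+\subset\Lambda$ of positive measure, saturated by stable leaves, on which $S_r\varphi\le sr/2+C$ for all $r$. There is a similar set $Y^-$ for backward sums, saturated by unstable leaves. By \eqref{cyl} and Proposition~\ref{gmy}, the set $\Lambda_i'=Y^-\cap\Lambda_i\cap F^{-1}Y^+$ has measure $\asymp\mu(\Lambda_i)$.

Suppose that $R_i=n$ is large and that $S_n\varphi<\kappa n$ somewhere on $\Lambda_i$. By \eqref{holder}, $S_n\varphi\le2\kappa n$ on all of $\Lambda_i$. Take $x\in\Lambda'_i$, and consider the sequence $\varphi(f^kx)1_{[0,n)}(k)$. By the maximal inequality, its centered maximal function exceeds $s/2$ at no more than $8\kappa n/s=n/2$ places. At every other $j\in[0,n)$, the point $y=f^jx$ satisfies \eqref{max}. So $N_R\ge n/2$ on $\Lambda'_i$, for a fixed block $P(\eps,\ell)$. Summing over these $i$ and applying Theorem~\ref{A}(1) proves the lemma.
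\end{proof}

\subsection{Large deviations}

We prove Theorem~\ref{D}. The implication $(2)\Rightarrow(1)$ is trivial.

\smallskip
\emph{$(3)\Rightarrow(2)$.} Take $\varphi$ from Lemma~\ref{detect}, with $\eta\le\kappa/8$. If $R(x)\ge2n/\kappa$ and $S_R\varphi(x)\ge\kappa R$, then
$$\sum_{0\le i<R}S_n\varphi(f^ix)\ge n(S_R\varphi(x)-n)\ge\kappa nR/2.$$
So $S_n\varphi(f^ix)\ge\kappa n/4$ for at least $\kappa R/4$ values of $i<R$. Integrating over $\Lambda$, we get
\begin{equation}\label{LD}
\ct(2n/\kappa)\le\frac4\kappa\,\mu\{S_n\varphi\ge\kappa n/4\}+O(e^{-cn}).
\end{equation}
This gives (2) for both kinds of rate.

\smallskip
\emph{$(1)\Rightarrow(3)$.} Code the given structure by two-sided words. Let $\nu$ be the Gibbs measure on words and $F$ the shift. Take a continuous projective observable $\psi$ with $|\psi|\le1$ and mean zero, and put $\Psi=S_R\psi$, so that $\int\Psi\,d\nu=0$. Fix $t>0$ and a large $H$.

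The tangent spaces of the leaves are uniformly continuous on $\Lambda$, and cylinders shrink uniformly. So $\Psi1_{\{R\le H\}}$ is uniformly within $t$ of a bounded function $\Psi'$ of finitely many coordinates. For large $H$ we have $|\int\Psi'd\nu|\le2t$. For $0\le i<R$,
$$|S_n\psi\circ f^i|\le R+H+tn+\max_{m\le n}\Big|\sum_{j=1}^m\Psi'\circ F^j\Big|+\sum_{j=1}^n(R1_{\{R>H\}})\circ F^j.$$
We must estimate the right side for the measure $R\,d\nu$. By bounded distortion, the law of the coordinates $j\ge1$ for this measure is at most $C$ times their law for $\nu$.

The event $R>tn$ has the required measure, by hypothesis. The maximum exceeds $3tn$ with exponentially small probability, by the standard large deviation bound for bounded H\"older functions of a Gibbs--Markov map.

By bounded distortion, the last sum is stochastically dominated by a sum of $n$ independent copies of a variable $\xi\ge0$ with $\mathbb P(\xi>y)=C\nu\{R>\max(y,H)\}$. For large $H$ we have $\mathbb E\xi<t$. By the classical inequalities for independent sums \cite{N}, such a sum exceeds $2tn$ with probability $O(n^{-a})$ if $\xi$ has tail $O(y^{-a-1})$. It does so with probability $O(e^{-c'n^\tau})$ if $\xi$ has tail $O(e^{-cy^\tau})$. Thus $|S_n\psi|\le8tn$ outside a set of the required measure.\qed

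\subsection{Decay of correlations}

We prove Theorem~\ref{E}. Since $R$ is the first return time, $(f,\mu)$ is isomorphic to the tower $\{(x,i): x\in\Lambda,\ 0\le i<R(x)\}$. Mixing gives $\gcd\{R_i\}=1$.

Call a bounded function on the tower \emph{dynamically H\"older} if its variation over points of the same level, with the same symbols in positions $-m,\dots,m$, is exponentially small in $m$. We use two known results. Both assume that $\ct(n)=O(n^{-b})$ for some $b>0$. Put $b'=b+\frac12\min\{b,1\}$.
\begin{itemize}
\item[(Y)] Correlations of dynamically H\"older functions are $O(n^{-b})$. See \cite{Y2}, and \cite[Appendix B]{MT} or \cite{KKM} for invertible towers.
\item[(G)] Let $\mathcal L$ be the transfer operator, with respect to $\mu$, of the quotient of $F$ by stable leaves. Let $T_0=I$, and let $T_k$ be the sum of all compositions of operators $v\mapsto\mathcal L(1_{\{R=j\}}v)$ whose indices $j$ add up to $k$. On H\"older functions of the future symbols,
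$$T_kv=c_k\int_\Lambda v\,d\mu+E_kv,\qquad c_k-c_{k-1}=O(k^{-b-1}),\qquad\|E_k\|=O(k^{-b'}).$$
This is Gou\"ezel's renewal theorem \cite[Theorem 1.1]{G1}, as applied to towers in that paper.
\end{itemize}

By \eqref{holder}, H\"older projective observables are dynamically H\"older. So (Y) gives $(2)\Rightarrow(4)$. For the converse, we first show that correlations come, to leading order, from pairs of times in a single excursion.

\begin{Lemma}\label{main}
Assume that $\ct(n)=O(n^{-b})$ with $b>0$. Let $\psi$ be a H\"older projective observable with mean zero, and let $q\ge2$ be an integer. For $x\in\Lambda$ put
$$D_n(x)=\sum_{\substack{0\le i<j<R(x)\\ n\le j-i\le qn}}\psi(f^ix)\,\psi(f^jx).$$
Then
$$\int_\Lambda D_n\,d\mu=\sum_{m=n}^{qn}\int\psi\,(\psi\circ f^m)\,d\mu+O(n^{1-b'}).$$
\end{Lemma}

\begin{proof}
We first remove the dependence on the past, as in \cite[Lemma 3.2]{MN}. Fix $\gamma_0\in\Gamma^u$, write $\bar x=\gamma^s(x)\cap\gamma_0$, and put
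$$g(x,i)=\sum_{k\ge i}\big(\psi(f^kx)-\psi(f^k\bar x)\big),\qquad\bar\psi=\psi-g+g\circ f.$$
By \eqref{holder}, $g$ is bounded. Splitting the series at $k=m/2$ shows that $g$ is dynamically H\"older. The function $\bar\psi$ has mean zero, is constant on stable leaves, and satisfies
$$\sum_{0\le i<R}|\bar\psi(x,i)-\psi(f^ix)|\le C.$$
So replacing $\psi$ by $\bar\psi$ changes $\int D_n\,d\mu$ by $O(n\,\mu\{R>n\})=O(n^{-b})$. The change in the sum of correlations telescopes to four correlations involving $g$, which are $O(n^{-b})$ by (Y). We may therefore work with $\bar\psi$.

Decompose according to the first and last visits to $\Lambda$ during $[1,m]$. This gives
$$\int\bar\psi\,(\bar\psi\circ f^m)\,d\mu=\int_\Lambda\sum_{0\le i<R-m}\bar\psi(x,i)\,\bar\psi(x,i+m)\,d\mu+\sum_{i+k+j=m}\int_\Lambda v'_j\,T_kv_i\,d\mu,$$
where
$$v_i=\mathcal L\big(1_{\{R\ge i\}}\bar\psi(\cdot,R-i)\big)\quad(i\ge1),\qquad v'_j=1_{\{R>j\}}\bar\psi(\cdot,j)\quad(j\ge0).$$
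It suffices to show that the last sum is $O(m^{-b'})$.

The H\"older norm of $v_i$ is $O(i^{-b-1})$, and the $L^1$ norm of $v'_j$ is $O(j^{-b-1})$. Since $b'\le b+1$, convolution with a sequence $O(m^{-b-1})$ preserves the bound $O(m^{-b'})$. This settles the contribution of the operators $E_k$.

The remaining part is the convolution $y*y'*c$, where $y_i=\int v_i\,d\mu$ and $y'_j=\int v'_j\,d\mu$. Both $y$ and $y'$ have sum $\int\bar\psi\,d\mu=0$. Hence their partial sums $Y_m$ and $Y'_m$ are $O(m^{-b})$. Summation by parts gives $y*y'*c=Y*y'*(c_k-c_{k-1})_k$, with $c_{-1}=0$. Finally,
\begin{align*}
(Y*y')_m&=Y_mY'_{\lfloor m/2\rfloor}+\sum_{j\le m/2}y'_j(Y_{m-j}-Y_m)+\sum_{m/2<j\le m}y'_jY_{m-j}\\
&=O(m^{-2b})+O\Big(m^{-b-1}\sum_{j=1}^mj^{-b}\Big)=O(m^{-b'}).\qedhere
\end{align*}
\end{proof}

Assume (4), and let $q=\lceil8/\kappa^2\rceil$. Since $\kappa$ does not depend on $\eta$ in Lemma~\ref{detect}, we may take $\varphi$ there with
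$$\eta:=\int\varphi\,d\mu\le\min\{\kappa/8,\ q^{-a-1}/4\}.$$
Put $\psi=\varphi-\eta$. Chebyshev's inequality and \eqref{LD} give $\ct(n)=O(n^{-b})$ with $b=\min\{a,1/2\}$. We show that any such bound improves to $\ct(n)=O(n^{-b''})$, where $b''=\min\{a,b'\}$. After finitely many steps this gives $\ct(n)=O(n^{-a})$, which is (2).

Write $\varphi_i=\varphi(f^ix)$. We have $D_n=0$ when $R<n$. In all cases
$$D_n\ge\sum\varphi_i\varphi_j-2\eta qnR,$$
where the sum is over the pairs that define $D_n$.

Suppose that $R\ge qn$ and $S_R\varphi\ge\kappa R$. Cut $[0,R)$ into at most $2R/(qn)$ intervals of length at most $qn$. By the Cauchy--Schwarz inequality, the sum of $\varphi_i\varphi_j$ over ordered pairs in a common interval is at least $\kappa^2qnR/2\ge4nR$. The pairs with $|i-j|<n$ contribute at most $2nR$. So for such $x$ the sum above is at least $nR$.

Together with Lemma~\ref{detect}, this gives
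$$\int_\Lambda D_n\,d\mu\ge n\,\ct(qn)-2\eta qn\,\ct(n)-O(e^{-cn}).$$
By Lemma~\ref{main} and (4), the left side is $O(n^{1-b''})$. Therefore
$$\ct(qn)\le\tfrac12q^{-a}\,\ct(n)+O(n^{-b''}).$$
The numbers $x_j=q^{jb''}\ct(q^j)$ thus satisfy $x_{j+1}\le x_j/2+C$, so they are bounded. As $\ct$ is nonincreasing, $\ct(n)=O(n^{-b''})$. This completes the proof of Theorem~\ref{E}.\qed

\end{document}
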